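# Quasi-isometric rigidity of handlebody groups, Torelli groups and Johnson kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that handlebody groups and Torelli groups of genus at least 3, and Johnson kernels of genus at least 4, are quasi-isometrically rigid, and we compute their quasi-isometry groups. Following Korkmaz and Schleimer, we recognise Dehn twists intrinsically and then use the rigidity of a complex of curves. The new ingredient is a rigidity theorem for coarsely embedded products of trees, which makes this recognition possible in distorted subgroups of the mapping class group.

## 1. Introduction

Let $S$ be a closed oriented surface of genus $g$ bounding a handlebody. A *meridian* is a curve on $S$ that bounds a disk in the handlebody. Let $M$ be the mapping class group of $S$, and $M^\pm$ the extended mapping class group. We consider the following groups $G$, each normal in the indicated group $\widehat G$.

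| $G$ | $\widehat G$ |
|---|---|
| the handlebody group $\mathcal H_g$, or its subgroup $\mathcal T_g$ generated by meridian twists | the extended handlebody group $\mathcal H_g^\pm$ |
| the Torelli group $\mathcal I_g$, or the Johnson kernel $\mathcal K_g$ | $M^\pm$ |

Subgroups of $M$ carry the restriction of a word metric $d$ on $M$. A map $\Phi$ is a *coarse embedding* if
$$\beta_-(d(x,y))\le d(\Phi x,\Phi y)\le\beta_+(d(x,y))$$
for increasing *control functions* $\beta_\pm$ tending to infinity. It is a *coarse equivalence* if it is also coarsely onto. When $G$ is finitely generated, its coarse self-equivalences are exactly the quasi-isometries of its own word metric.

**Theorem A.** *Let $g\ge3$ and let $G$ be one of the four groups above. For every coarse equivalence $\Phi\colon G\to G$ there is a unique $h\in\widehat G$ such that $\Phi$ is at bounded distance from $x\mapsto hxh^{-1}$. The elements $\Phi(x)^{-1}hx$ lie in a finite set depending only on the control functions.*

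The groups $\mathcal H_g$ and $\mathcal I_g$ are finitely generated for $g\geq 3$ [Su, Jo], and $\mathcal K_g$ is for $g\ge4$ [CEP].

**Corollary B.** *Let $G$ be $\mathcal H_g$ or $\mathcal I_g$ with $g\ge3$, or $\mathcal K_g$ with $g\ge4$. Then $\mathrm{QI}(G)\cong\widehat G$. Every finitely generated group quasi-isometric to $G$ admits a homomorphism to $\widehat G$ with finite kernel and with image commensurable with $G$.*

The main step is the following result, whose precise form is Theorem 5.2.

**Theorem C.** *Let $g\ge3$ and let $G\le M$ preserve a Lagrangian subspace of $H_1(S;\mathbb Q)$. Every coarsely embedded product of $g-1$ binary trees in $G$ lies in a bounded neighbourhood of the stabiliser of a nonempty multicurve.*

Along the way we prove Conjecture 1 of Hagen and Sisto [HS].

**Theorem D.** *For $g\ge2$, the largest $k$ such that $F_2^k$ embeds in $\mathcal H_g$, either coarsely or quasi-isometrically, is $g-1$.*

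### Previous results

Quasi-isometric rigidity of $M$ itself is due to Behrstock–Kleiner–Minsky–Mosher [BKMM] and Hamenstädt [Ha].

Korkmaz and Schleimer [KS] proved that $\mathcal H_g^\pm$ is the automorphism group of the disk complex, and deduced that it has no outer automorphisms. Hensel [He] computed the abstract commensurators of $\mathcal H_g$ and $\mathcal T_g$. Hensel and Horbez [HH] proved measure equivalence rigidity of $\mathcal H_g$, and obtained the conclusion of Theorem A for automorphisms of Cayley graphs of $\mathcal H_g^\pm$. Quasi-isometric rigidity of handlebody groups is recorded as open in [HH] and is posed in [AHHW, §2.3]. Corollary B settles it for all $g\ge3$. We do not treat genus 2, where the disk complex is not rigid.

For $\mathcal I_g$ and $\mathcal K_g$, the commensurators were computed by Farb–Ivanov [FI], Brendle–Margalit [BrM] and Kida [Ki]. Measure equivalence rigidity of the Torelli group is due to Chifan–Kida [CK]. The strongest quasi-isometry results we know of are those of Hagen and Sisto [HS]. They show that $g-1$ is the largest number of factors of a coarsely embedded product of free groups in either group, and deduce that no Torelli group is quasi-isometric to a Johnson kernel.

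### Method

The idea of [KS], after Ivanov, is to recognise twists about nonseparating meridians inside abelian subgroups of maximal rank, then recover the remaining meridians, and finally apply rigidity of the disk complex. Section 6 carries this out for coarse equivalences.

To make that possible we study random rays in a product of trees. If their images backtracked at a positive rate, differentiation would produce a cube with one more dimension than the surface has room for (Section 4). This yields Theorem C (Section 5).

Counting arguments showing that most directions of a coarsely embedded tree are undistorted appear in [HuS, HS]. The differentiation is in the spirit of Eskin–Fisher–Whyte [EFW]. Bowditch [Bo] used products of trees to prove rigidity of the Weil–Petersson metric.

## 2. Preliminaries

In Sections 2–4 we allow $g\ge2$. Curves and subsurfaces are essential and are taken up to isotopy. Curves are *disjoint* if their intersection number is zero. For a multicurve $R$, let $\mathrm{Tw}(R)$ be the group generated by the twists $T_c$ with $c\in R$.

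### 2.1 Small and big regions

A *domain* is a connected subsurface, possibly $S$, other than an annulus or a pair of pants. A *region* is a possibly empty disjoint union of domains. The *span* of a family of domains is the region filled by their curves. It is the smallest region containing them all, and it is disjoint from any subsurface that is disjoint from each of them. Let $U\wedge U'$ be the span of the domains contained in both $U$ and $U'$.

Let $M(U)$ be the group generated by twists about curves in $U$, including peripheral ones. Fix $G\le M$. A region $U$ is *small* if $G\cap M(U)$ is virtually abelian, and *big* otherwise. Subregions of small regions are small. We assume throughout:

$(*)$ *Every one-holed torus is small.*

Then every big region has $|\chi|\ge2$. Since $|\chi(S)|=2g-2$, we obtain:

$(**)$ *There are at most $g-1$ pairwise disjoint big regions. If there are $g-1$, each has $|\chi|=2$ and their complement is a union of annuli.*

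**Lemma 2.1.** *If $G$ preserves a Lagrangian $\Lambda\subset H_1(S;\mathbb Q)$, then $(*)$ holds. This applies to the four groups of Theorem A.*

*Proof.* Let $Y$ be a one-holed torus and $H=H_1(Y;\mathbb Q)$. The kernel of $M(Y)\to SL_2(\mathbb Z)$ is cyclic and central, so it suffices to show that $G\cap M(Y)$ has virtually cyclic image. This is clear if $\Lambda\cap H$ is a line. Otherwise $\Lambda\cap H=0$, and $\Lambda$ projects onto $H$. For $x\in G\cap M(Y)$ and $v\in\Lambda$ we have $xv-v\in\Lambda\cap H=0$, so $x$ acts trivially on $H$.

For the last assertion, $\mathcal H_g$ preserves the span of the meridians, and $\mathcal I_g$ preserves every Lagrangian. ∎

### 2.2 Known tools

Fix a complete marking $\nu_0$. For a domain or annulus $Z$, let $\pi_Z(x)$ be the projection of $x\nu_0$ to the curve graph $\mathcal C(Z)$, and let $d_Z(x,y)=\operatorname{diam}(\pi_Z x\cup\pi_Z y)$. The graphs $\mathcal C(Z)$ are uniformly hyperbolic [MM1]. A multicurve *cuts* $Z$ if its projection to $Z$ is nonempty.

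Let $d_P(x,y)$ be the pants graph distance between the bases of $x\nu_0$ and $y\nu_0$. Put $[t]_\kappa=t$ if $t\ge\kappa$, and $[t]_\kappa=0$ otherwise. The symbol $\asymp$ allows multiplicative and additive errors, and $C$ denotes uniform constants that may change from line to line. For a suitable $\kappa_0$ the following hold.

**(F1) Distance formulas** [MM2, Br]. For each $\kappa\ge\kappa_0$ we have $d(x,y)\asymp\sum_Z[d_Z(x,y)]_\kappa$, summed over domains and annuli. The sum over domains alone is $\asymp d_P(x,y)$.

**(F2)** If $d_Y(x,y)\ge\kappa_0$ and $\partial Y$ cuts $Z$, then $\pi_Z(\partial Y)$ is within $C$ of any geodesic from $\pi_Zx$ to $\pi_Zy$. This combines the bounded geodesic image theorem [MM2] and Behrstock's inequality [Be].

**(F3) Product regions** [BM1]. The markings whose base contains a multicurve $\tau$ coarsely form the product of the marking graphs of the components of $S\setminus\tau$ and the annular graphs of $\tau$. Such markings project within $C$ of $\pi_Z(\tau)$ whenever $\tau$ cuts $Z$. We take $\kappa_0$ much larger than this bound.

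**(F4) Hierarchy paths** [MM2, §§5, 6, 8]. The markings $x\nu_0$ and $y\nu_0$ are joined by a path of length at most $Cd(x,y)+C$ along which the base changes at most $Cd_P(x,y)+C$ times.

**(F5) Medians** [BM2]. There is a map $\mu\colon M^3\to M$ such that each $\pi_Z\mu(x,y,z)$ is within $C$ of a centre of the triangle $\pi_Zx,\pi_Zy,\pi_Zz$.

**(F6) Finitely many hyperbolic spaces** [BBF], [HP, Theorem 3.1]. There are finitely many hyperbolic geodesic spaces $X_a$ and Lipschitz maps $\pi_a\colon M\to X_a$ with two properties. The pulled-back pseudometrics $\rho_a$ satisfy $\rho:=\sum_a\rho_a\asymp d_P$. Also, $\pi_a\mu(x,y,z)$ is within $C$ of a centre of $\pi_ax,\pi_ay,\pi_az$.

(The $X_a$ are the quasi-trees of curve graphs of [BBF]. We give annuli their own colours and discard those factors. The comparison with $d_P$ follows from the distance formula of [BBF] in each factor and (F1).)

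**(F7) Subgroups** [Iv, BLM]. Let $M[3]$ be the finite-index subgroup acting trivially on $H_1(S;\mathbb Z/3)$. Each subgroup of $M[3]$ is free abelian or contains $F_2$. An abelian subgroup $A\le M[3]$ has a canonical reduction multicurve $R$. On each component of $S\setminus R$, it induces either the trivial group or a cyclic group generated by a pseudo-Anosov map. We call components of the second kind *active*. Elements acting trivially on all components lie in $\mathrm{Tw}(R)$. A curve fixed by $A$ is disjoint from $R$ and cuts no active component.

**Lemma 2.2.** *There is $C$ such that every virtually abelian subgroup of $M$ has at most $Cn^C$ elements of length at most $n$, for all $n\geq1$.*

*Proof.* We may assume the subgroup lies in $M[3]$. An element of length at most $n$ has translation length $O(n)$ on the curve graph of each active component. Pseudo-Anosov translation lengths are bounded below [MM1], so there are $O(n)$ possible restrictions to each component. Two elements with the same restrictions differ by a multitwist of length at most $2n$, whose exponents are $O(n)$ by (F1). ∎

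### 2.3 Notation

Write $(y|z)_x=\frac12(\rho(x,y)+\rho(x,z)-\rho(y,z))$. By (F6) and the triangle inequality,
$$(y|z)_x=\rho(x,\mu(x,y,z))+O(1),\qquad (z|y')_x\le(z|y)_x+(z|y')_y.\tag{1}$$

The motion from $x$ to $y$ outside a region $U$ is measured by
$$m_\kappa(x,y;U)=\sum_{\text{domains }Y\not\subset U}[d_Y(x,y)]_\kappa .$$
This is unchanged if we *trim* $U$, that is, replace it by the span of the domains $Y\subset U$ with $d_Y(x,y)\ge\kappa$. For $\kappa\ge\kappa_0$ we have
$$m_\kappa(x,y;U\wedge U')\le m_\kappa(x,y;U)+m_\kappa(x,y;U'),\tag{2}$$
$$m_{3\kappa}(x,y;U)\le 3m_\kappa(x',y';U)+C_\kappa\big(d_P(x,x')+d_P(y,y')+1\big).\tag{3}$$
For (3), note that one of $d_Y(x,x')$, $d_Y(x',y')$, $d_Y(y',y)$ is at least $d_Y(x,y)/3$, and use (F1).

## 3. Two estimates

The first estimate says that the sides of an approximate rectangle move in disjoint regions.

**Lemma 3.1.** *There is $\kappa\ge\kappa_0$ with the following property. Suppose $p,y_1,\dots,y_l$ and $q_{ij}$ $(i<j)$ are points of $M$ such that all of*
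$$(y_i|y_j)_p,\qquad(p|q_{ij})_{y_i},\qquad(p|q_{ij})_{y_j}$$
*are at most $\Delta$. Then there are pairwise disjoint regions $U_i$ with $m_\kappa(p,y_i;U_i)\le C_l(\Delta+1)$.*

*Proof.* By (2) it suffices to treat $l=2$. Call the points $p,y,y',q$, and put
$$\bar y=\mu(p,q,y),\quad \bar y'=\mu(p,q,y'),\quad \bar p=\mu(p,\bar y,\bar y'),\quad \bar q=\mu(q,\bar y,\bar y').$$
By (1), the points $\bar p,\bar y,\bar y'$ are within $\rho$-distance $C(\Delta+1)$ of $p,y,y'$.

In each $\mathcal C(Y)$, the points $\bar y,\bar y'$ project near a geodesic from $p$ to $q$. The point $\bar p$ projects near the earlier of the two, and $\bar q$ near the later. So in each $\mathcal C(Y)$, up to uniformly bounded error, one of the following holds:

1. $\bar p=\bar y'$ and $\bar y=\bar q$;
2. $\bar p=\bar y$ and $\bar y'=\bar q$.

Take $\kappa_1$ large compared with these errors and the constants in (F2). Let $Y,Z$ be domains with $d_Y(\bar p,\bar y)\ge\kappa_1$ and $d_Z(\bar p,\bar y')\ge\kappa_1$. Then only the first alternative holds for $Y$ and only the second for $Z$, so $Y\ne Z$.

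Suppose they are not disjoint. By symmetry we may assume that $\partial Y$ cuts $Z$. Apply (F2) to the pairs $(\bar p,\bar y)$ and $(\bar y',\bar q)$. It shows that $\pi_Z(\partial Y)$ is near both $\pi_Z\bar p$ and $\pi_Z\bar y'$, a contradiction.

So the span of all such $Y$ is disjoint from the span of all such $Z$. Take $\kappa=3\kappa_1$ and apply (3). ∎

Fix this $\kappa$ from now on. Given $\eta>0$, call a pair $(x,y)\in G\times G$ *$n$-rich* if
$$m_{3\kappa}(x,y;U)>\eta n\quad\text{for every small region }U.$$

**Lemma 3.2.** *For every $L\geq1$ there is $\eta>0$ such that, for all large $n$ and all $x\in G$, there are at most $2^{n/2}$ elements $y\in G$ with $d(x,y)\le2Ln$ for which $(x,y)$ is not $n$-rich.*

*Proof.* We begin with a count similar to one in [HS]. By (F4), an element of $M$ of length $O(Ln)$ and $d_P$-length $O(\eta n)$ is reached by a marking path of length $O(Ln)$ consisting of $O(\eta n)$ runs with constant base. A run of length $j$ has at most $C(1+j)^{3g-3}$ possible endpoints. Choosing the run lengths and using the AM–GM inequality, we find at most $(CL/\eta)^{C\eta n}$ such elements. For small $\eta$ this is at most $2^{n/8}$.

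Smallness is $G$-invariant, so assume $x=1$. Suppose $m_{3\kappa}(1,y;U)\le\eta n$ with $U$ small, and trim $U$ at threshold $3\kappa$.

Let $Z$ be a domain or annulus cut by $\partial U$. Then $Z$ meets one of the domains $Y$ spanning $U$ and is not contained in it, so $\partial Y$ cuts $Z$. Since $\partial Y$ and $\partial U$ are disjoint, (F2) shows that $\pi_Z(\partial U)$ lies near a geodesic from $\pi_Z1$ to $\pi_Zy$.

By (F3), choose $u\in M$ such that:

- $u^{-1}U$ lies in a fixed finite set of regions;
- $\pi_Zu$ is near $\pi_Z(\partial U)$ if $\partial U$ cuts $Z$, and near $\pi_Z1$ otherwise.

The group $M(U)$ acts coboundedly on the factors in (F3) that belong to $U$. So there is $w\in M(U)u$ with $\pi_Zw$ near $\pi_Zy$ for $Z\subset U$, and near $\pi_Zu$ for all other $Z$.

Both $d_Z(1,u)$ and $d_Z(w,y)$ are at most $C$ when $Z\subset U$, and at most $d_Z(1,y)+C$ otherwise. By (F1), with a larger threshold, $u$ and $u'=w^{-1}y$ have length $O(Ln)$ and $d_P$-length $O(\eta n)$ for large $n$. So there are at most $C2^{n/4}$ possible triples $(u,u',U)$.

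We have $y\in M(U)uu'$. If $y,y'\in G$ give the same triple, then $y'y^{-1}$ has length at most $4Ln$ and lies in the virtually abelian group $G\cap M(U)$. By Lemma 2.2, each triple accounts for only polynomially many $y$. ∎

## 4. Random rays do not backtrack

Let $W$ be the rooted tree of finite binary words, and fix $k\ge\max(2,g-1)$. The product $W^k$ has root $o$ and is a monoid under concatenation.

A map $f\colon W^k\to G$ is *$L$-regular* if adjacent vertices go to points at distance at most $L$ and each fibre has at most $L$ elements. Coarse embeddings are regular, with $L$ depending only on the control functions. If $f$ is $L$-regular, so is $f_v(w)=f(vw)$. Fix $L$, and let $\eta$ be given by Lemma 3.2.

Let $\xi=(\xi_1,\dots,\xi_k)$ be independent uniformly random infinite binary words. For $s\in\mathbb N^k$, let $\xi(s)\in W^k$ consist of their prefixes of lengths $s_1,\dots,s_k$. Let $e_i$ be the standard basis vectors and $\mathbf 1=\sum e_i$.

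**Proposition 4.1.** *Uniformly over $L$-regular maps $f$, points $z\in M$ and indices $i$,*
$$\mathbb E\,\big(z\,\big|\,f(\xi(ne_i))\big)_{f(o)}=o(n).$$

*Proof.* Suppose this fails, say for $i=1$. Then there is $c>0$ such that, for arbitrarily large $n$, there are $f_n$ and $z=z_n$ with
$$\mathbb E\,(z|u(ne_1))_{u(0)}\ge cn,\qquad\text{where }u(s)=f_n(\xi(s)).$$

**Step 1: localisation.** Choose $\theta>0$ so small that the inequality persists, with $c/2$ in place of $c$, when $0$ and $ne_1$ are both translated by any $(0,s_2,\dots,s_k)$ with $0\le s_j\le\theta n$. This is possible because $u$ is uniformly Lipschitz.

Let $s$ be uniform in $\{0,\dots,n-1\}\times\{0,\dots,\lfloor\theta n\rfloor\}^{k-1}$ and independent of $\xi$. Fix $r$. Cut each translated segment into pieces of length $r$, apply the second part of (1), and average over the translates and the $r$ offsets. For $n$ large compared with $r$, we get
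$$\mathbb E\,(z|u(s+re_1))_{u(s)}\ge cr/2-Cr^2/n\ge cr/3.\tag{4}$$

**Step 2: branching.** Put $\xi_i^0=\xi_i$. Obtain $\xi_i^1$ by keeping the first $s_i$ letters of $\xi_i$ and resampling the rest independently. For $\alpha\in\{0,1\}^k$, put $\xi^\alpha=(\xi_i^{\alpha_i})_i$. Each $(s,\xi^\alpha)$ has the same law as $(s,\xi)$. For $v\in\mathbb Z^k$, define
$$x^\alpha(v)=f_n\big(\xi^\alpha((s+v)^+)\big),$$
where $+$ denotes the coordinatewise positive part. If $v_i\le0$, then $x^\alpha(v)$ does not depend on $\alpha_i$.

Write $x=x^0(0)$, $y^0=x^0(re_1)$ and $y^1=x^{e_1}(re_1)$. The product $(z|y^0)_x$ is at most $Cr$, and it is the sum of the corresponding Gromov products in the spaces $X_a$. By (4), in some $X_a$ that product is at least $c_1r$ with probability at least $c_1$. Here $c_1>0$ is independent of $r$ and $n$.

Given $s$ and $\xi(s)$, the points $y^0,y^1$ are independent and identically distributed. By Jensen's inequality, both satisfy this bound with probability at least $c_1^2$. Hyperbolicity of $X_a$ then gives, for large $r$,
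$$\mathbb P\big[(y^0|y^1)_x\ge c_1r/2\big]\ge c_1^2.\tag{5}$$

**Step 3: differentiation.** Pass to a subsequence of $n$ along which
$$\ell_a(v)=\lim_n\big(\mathbb E\,\rho_a(x^0(0),x^0(v))^2\big)^{1/2}$$
exists for all $a$ and all $v\in\mathbb Z^k$. For fixed $w$, the total variation distance between the laws of $s$ and $s+w$ tends to zero. So the pair $x^\alpha(w),x^\alpha(w+v)$ gives the same limit. By Minkowski's inequality, $\ell_a$ is subadditive. Let $r\to\infty$ through the factorials. By Fekete's lemma, $\ell_a(rv)/r$ converges for each $v\in\mathbb Q^k$.

Fix $a$, $\alpha$ and $v,w\in\mathbb Q^k$, and consider the three points
$$x^\alpha(rw),\qquad x^\alpha(rw+rv),\qquad x^\alpha(rw+2rv).$$
Let $A,B$ be the consecutive $\rho_a$-distances, and $E$ the distance between the outer points. Then
$$D:=2A^2+2B^2-E^2=(A-B)^2+\big((A+B)^2-E^2\big)\ge0,$$
and $\lim_n\mathbb E D=4\ell_a(rv)^2-\ell_a(2rv)^2=o(r^2)$. Choose $n=n(r)$ growing fast enough that each of these countably many variables satisfies $D/r^2\to0$ in probability.

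By Lemma 3.2, for each rational $t>0$ and each $i$,
$$\big(x^0(rt\mathbf 1),\,x^{e_i}(rt\mathbf 1)\big)\text{ is $rt$-rich}\tag{6}$$
with probability at least $1-L2^{-rt/2}$. Indeed, given $s$ and $\xi$, the second vertex is uniform among $2^{rt}$ vertices within $2rt$ of the first.

By a diagonal argument, choose for each $r$ an outcome in the event (5), in such a way that every $D/r^2$ tends to zero and every condition (6) eventually holds.

Fix a nonprincipal ultrafilter; all remaining limits in this proof are taken along it. Rescaling $X_a$ by $1/r$ at $\pi_ax$ gives an $\mathbb R$-tree $\mathbb T_a$. The formula $F_a^\alpha(v)=\lim\pi_ax^\alpha(rv)$ defines Lipschitz maps on $\mathbb Q^k$, which extend to maps
$$F_a^\alpha\colon\mathbb R^k\to\mathbb T_a.$$
The equation $D=0$ forces $A=B=E/2$, so these maps preserve midpoints.

**Step 4: the limit maps.** Each line in $\mathbb R^k$ is sent to a point or to a complete geodesic traversed at constant speed. Parallel lines have images at bounded distance, and complete geodesics at bounded distance in a tree coincide. Hence a nonconstant $F_a^\alpha$ has image in a single geodesic and is affine. So there is a linear form $\lambda_a$ with
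$$d\big(F_a^\alpha(v),F_a^\alpha(w)\big)=|\lambda_a(v-w)|.$$
The same form works for every $\alpha$, because the maps agree on the negative orthant.

Say that $a$ has *type $i$* if $\lambda_a$ is a nonzero multiple of the $i$-th coordinate. We have:

- **(i)** If $a$ has type $i$, then $F_a^\alpha(v)=F_a^\alpha(v_ie_i)$ depends only on $v_i$ and $\alpha_i$.
- **(ii)** If $a$ does not have type $i$, then $F_a^\alpha(v)$ does not depend on $\alpha_i$. Indeed, we may move $v$ along $\ker\lambda_a$ until $v_i\le0$.

Consider the paths $\gamma_a^0(t)=F_a^0(te_1)$ and $\gamma_a^1(t)=F_a^{e_1}(te_1)$ for $t\ge0$. They have the same origin and the same speed. Call $a$ *splitting* if they differ for all $t>0$. In that case $a$ has type 1, by (ii), and the two paths together form a line. Fix a rational $t>0$ such that $\gamma_a^0=\gamma_a^1$ on $[0,2t]$ for all nonsplitting $a$.

By (5), there is an index $b$ whose two paths share a nondegenerate initial segment. Thus $b$ is nonsplitting and $\lambda_b(e_1)\ne0$.

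**Step 5: a cube of dimension $k+1$.** For $\alpha\in\{0,1\}^k$ and $j\in\{0,1\}$, write $\alpha[j]=(j,\alpha_2,\dots,\alpha_k)$. Put $v=t\mathbf 1$ and $v'=v+te_1$, and define
$$p(0,\alpha)=x^\alpha(rv),\qquad p(1,\alpha)=\mu\big(x^\alpha(rv),\,x^{\alpha[0]}(rv'),\,x^{\alpha[1]}(rv')\big).$$
By (F6), (i) and (ii), the limit of $p(\epsilon,\alpha)$ in $\mathbb T_a$ is as follows.

- If $a$ is splitting, it is $\gamma_a^{\alpha_1}(t)$, which depends only on $\alpha_1$.
- If $a$ has type $j\ge2$, it is $F_a^\alpha(te_j)$, which depends only on $\alpha_j$.
- Otherwise it is $F_a^0(v)$ for $\epsilon=0$ and $F_a^0(v')$ for $\epsilon=1$, so it depends only on $\epsilon$.

In each tree, therefore, the limit depends on at most one of the $k+1$ cube coordinates. Apply Lemma 3.1 to $p=p(0,0)$ and its neighbours $y_0=p(1,0)$ and $y_i=p(0,e_i)$, taking $q_{ij}$ to be the fourth vertex of the corresponding face. The hypothesis holds with $\Delta=o(r)$. We obtain disjoint regions $U_0,\dots,U_k$ with $m_\kappa(p,y_i;U_i)=o(r)$.

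By (6), the regions $U_1,\dots,U_k$ are big. Since $k\geq g-1$, statement $(**)$ forces $U_0$ to be empty. Then (F1) gives $d_P(p,y_0)=o(r)$. But $b$ falls in the third case above, so $\rho_b(p,y_0)/r\to t|\lambda_b(e_1)|>0$. This contradicts (F6). ∎

Put $p=f(o)$ and $y_i=f(\xi(ne_i))$. Call $\xi$ *good for $(f,n)$* if every pair $(p,y_i)$ is $n$-rich and there are pairwise disjoint regions $U_1,\dots,U_k$ with
$$m_\kappa(p,y_i;U_i)\le\eta n/10.\tag{7}$$
These regions are necessarily big.

**Proposition 4.2.** *As $n\to\infty$, the probability that $\xi$ is good for $(f,n)$ tends to 1, uniformly over $L$-regular maps $f$.*

*Proof.* Richness follows from Lemma 3.2. Put $q_{ij}=f(\xi(ne_i+ne_j))$. Conditioning on $\xi_j$ and applying Proposition 4.1 with $z=y_j$ gives $\mathbb E(y_i|y_j)_p=o(n)$. Conditioning on $\xi_i$ and applying it to $f_{\xi(ne_i)}$ with $z=p$ gives $\mathbb E(p|q_{ij})_{y_i}=o(n)$, and likewise at $y_j$. Now use Markov's inequality and Lemma 3.1. ∎

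*Proof of Theorem D.* If $k\ge g$, then Proposition 4.2 and $(**)$ show that there is no regular map $W^k\to\mathcal H_g$. Hence there is no coarse embedding of $F_2^k$.

Conversely, $S$ contains $g-1$ disjoint four-holed spheres $Y_i$ bounded by meridians. Every curve in $Y_i$ is a meridian, so $M(Y_i)\le\mathcal H_g$. Choose in each $M(Y_i)$ a copy of $F_2$ with quasi-isometrically embedded orbits in $\mathcal C(Y_i)$. By (F1), their product is undistorted in $M$, and hence in $\mathcal H_g$. ∎

## 5. Rigidity of products of trees

From now on $g\ge3$ and $k=g-1$.

The *frontier* $\operatorname{fr}U$ of a region is the set of curves isotopic to exactly one boundary component of $U$. If $V\subset U$ and $\chi(V)=\chi(U)$, then $U\setminus V$ is a union of annuli, so $\operatorname{fr}V=\operatorname{fr}U$.

A *tiling* is a multicurve $\sigma=\bigcup_i\operatorname{fr}U_i$, where $U_1,\dots,U_k$ are disjoint big regions. By $(**)$, each $U_i$ is a four-holed sphere, a two-holed torus, or a pair of one-holed tori. Each curve of $\sigma$ lies in exactly two of the frontiers. Therefore **any $k-1$ of the frontiers already have union $\sigma$.**

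Since $g\ge3$, two disjoint one-holed tori never share their boundary. It follows that every component of $S\setminus\sigma$ has $|\chi|\le2$. It also follows that the two sides of a curve of $\sigma$ are distinct components with total $|\chi|\ge3$.

**Lemma 5.1.** *If disjoint big regions $V_1,\dots,V_k$ define $\sigma$, and a tiling $\tau$ cuts none of their components, then $\tau=\sigma$.*

*Proof.* Each curve of $\tau$ is the core of an annulus complementary to $\bigcup V_i$. It cannot have the same $V_i$ on both sides, since then its two sides would lie in one component of $S\setminus\tau$. So $\tau\subset\sigma$. If a curve of $\sigma$ were missing from $\tau$, some component of $S\setminus\tau$ would have $|\chi|\ge3$. ∎

For a finite set $\Theta$ of curves or multicurves, let $G_\Theta$ be the subgroup of $G$ fixing all the curves involved. A subset $E\subset G$ *tracks* $\Theta$ if $\{x^{-1}\Theta:x\in E\}$ is finite. Equivalently, $E$ lies in a bounded neighbourhood of $G_\Theta$. A subgroup tracks $\Theta$ exactly when it virtually fixes $\Theta$.

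The $i$-th *axis* of $W^k$ is the set of vertices whose other coordinates are empty.

**Theorem 5.2.** *Assume $(*)$, and let $f\colon W^k\to G$ be $L$-regular.*

- (a) *The image of $f$ tracks exactly one tiling, $\sigma(f)$.*
- (b) *All the tilings $f(v)^{-1}\sigma(f)$ lie in a finite set depending only on $G$ and $L$.*
- (c) *If two regular maps $f,f'$ agree on $k-1$ axes, then $\sigma(f)=\sigma(f')$.*

*Proof.* We first record a comparison principle, valid for $n$ large in terms of $L$. Suppose that $(x,y)$ is $n$-rich and that $d(x,x'),d(y,y')\le L$. Let $U,U'$ be regions with $|\chi|=2$ such that $m_\kappa(x,y;U)$ and $m_\kappa(x',y';U')$ are at most $\eta n/10$. By (2) and (3),
$$m_{3\kappa}(x,y;U\wedge U')\le 4\eta n/10+CL<\eta n.$$
So $U\wedge U'$ is big. It therefore has $|\chi|=2$, and
$$\operatorname{fr}U=\operatorname{fr}U'.\tag{8}$$

*A typical tiling.* Fix $n$ so large that (8) applies and that $\xi$ is good with probability at least $1-\frac1{10(k+1)}$, for every $L$-regular map. A good $\xi$ determines a tiling through (7). By (8), its $i$-th frontier depends only on the pair $(p,y_i)$. So two good tuples differing in just one coordinate determine the same tiling.

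Take two independent tuples and pass from one to the other one coordinate at a time. With probability at least $0.9$, all $k+1$ tuples involved are good, and so they give the same tiling. Hence a single tiling $\sigma_n(f)$ arises from a good $\xi$ with probability at least $0.9$.

*Independence of the root.* Let $v$ be a neighbour of $o$, and let $\xi'$ be random. Then $v\xi'$ has the law of $\xi$ conditioned on an event of probability $1/2$. So with probability at least $0.8$ it is good for $f$ and gives $\sigma_n(f)$. With probability at least $0.9$, the tuple $\xi'$ is good for $f_v$ and gives $\sigma_n(f_v)$.

Choose $\xi'$ with both properties. The corresponding pairs have endpoints within $L$ of each other, so (8) gives $\sigma_n(f_v)=\sigma_n(f)$. By induction this holds for all $v\in W^k$.

*Finiteness.* Trim the regions in (7). Then $p^{-1}U_i$ is spanned by domains $Y$ with $d_Y(1,p^{-1}y_i)\ge\kappa$, where $p^{-1}y_i$ has length at most $Ln$. There are finitely many such domains. Applying this to each $f_v$ shows that all $f(v)^{-1}\sigma_n(f)$ lie in a finite set depending only on $L$ and $n$.

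*Uniqueness.* Suppose the image of $f$ tracks a tiling $\tau$, and let $U_\tau$ be the region complementary to $\tau$. The markings $f(v)\nu_0$ are within bounded distance of markings containing $\tau$. By (F3) and (3), $m_{3\kappa}(p,y_i;U_\tau)$ is bounded independently of $n$.

For large $n$, choose a good $\xi$ giving $\sigma_n(f)$. By (2) and richness, the regions $V_i=U_i\wedge U_\tau$ are big. They have the same frontiers as the $U_i$, and $\tau$ cuts none of their components. Lemma 5.1 gives $\tau=\sigma_n(f)$ for all large $n$.

So there is only one tracked tiling, and it equals $\sigma_n(f)$ for every $n$ allowed above. This proves (a) and (b).

For (c), use a common $L$, and choose one $\xi$ that gives the typical tiling for both maps. The two tilings share $k-1$ frontiers, so they are equal. ∎

Together with Lemma 2.1, this proves Theorem C.

## 6. Proof of Theorem A

Let $G$ be one of the four groups, and let $\Phi\colon G\to G$ be a coarse equivalence with coarse inverse $\Psi$. Write $E\approx E'$ for finite Hausdorff distance. For subgroups, this is the same as commensurability. Call a set *uniformly finite* if it lies in a finite set that depends on $\Phi$ only through its control functions.

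### 6.1 Tilings are preserved

**Proposition 6.1.** *There is a permutation $\Phi_*$ of the tilings such that:*

- (a) *$\Phi(G_\Theta)\approx G_{\Phi_*\Theta}$ for every finite set $\Theta$ of tilings;*
- (b) *for every tiling $\sigma$, the set $\{\Phi(x)^{-1}\Phi_*(x\sigma):x\in G\}$ is uniformly finite.*

*Proof.* Let $U_1,\dots,U_k$ define $\sigma$. After adding annuli, we may take them to be unions of components of $S\setminus\sigma$. By (F7), choose free bases $a_i,b_i$ of rank two subgroups of $G\cap M(U_i)$. These subgroups commute and have trivial centres, so they generate their direct product.

Substituting $a_i,b_i$ for the letters in the $i$-th coordinate gives an injective regular map $e\colon W^k\to G_\sigma$. For $x\in G$, let $\sigma'(x)$ be the tiling tracked by $v\mapsto\Phi(xe(v))$. By Theorem 5.2(b), the set of all $\Phi(x)^{-1}\sigma'(x)$ is uniformly finite.

Suppose $s\in G_\sigma$ preserves each $U_i$. Replace the pairs $a_i,b_i$ by $sa_is^{-1},sb_is^{-1}$, one index at a time. By Theorem 5.2(c), the tracked tiling does not change. The final map $v\mapsto\Phi(xse(v)s^{-1})$ is at bounded distance from $v\mapsto\Phi(xse(v))$. Hence $\sigma'(xs)=\sigma'(x)$.

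Such elements $s$ form a finite-index subgroup of $G_\sigma$, so $\Phi(xG_\sigma)$ tracks $\sigma'(x)$. Since $xG_\sigma\approx G_{x\sigma}$, Theorem 5.2(a) shows that $\sigma'(x)$ is the unique tiling tracked by $\Phi(G_{x\sigma})$. Call it $\Phi_*(x\sigma)$. This gives (b).

By uniqueness, $\Psi_*$ is inverse to $\Phi_*$. Finally, $\Phi(G_\Theta)$ tracks $\Phi_*\Theta$, and $\Psi(G_{\Phi_*\Theta})$ tracks $\Theta$. This gives (a). ∎

Call a subgroup of $G$ *distinguished* if it is commensurable with $G_\Theta$ for a finite set $\Theta$ of tilings. Thus $\Phi$ permutes the commensurability classes of distinguished subgroups, and it respects finite intersections. It also preserves the property of being virtually $\mathbb Z^r$. Indeed, a subgroup coarsely equivalent to $\mathbb Z^r$ is finitely generated with polynomial growth of degree $r$, and (F7) applies.

### 6.2 Recognising twists

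Define the *basic vertices* to be:

- the nonseparating meridians, for $\mathcal H_g$ and $\mathcal T_g$;
- the separating curves, for $\mathcal K_g$;
- the separating curves and the bounding pairs, for $\mathcal I_g$.

For a bounding pair $c=\{a,b\}$, write $\langle T_c\rangle=\langle T_aT_b^{-1}\rangle$. In all cases, the commensurability class of $\langle T_c\rangle$ determines $c$.

**Lemma 6.2.** *Let $G=\mathcal I_g$ or $\mathcal K_g$. Up to commensurability, the distinguished subgroups that are virtually $\mathbb Z$ are exactly the groups $\langle T_c\rangle$ with $c$ basic.*

*Proof.* Let $Y$ be a four-holed sphere and $F\le M(Y)$ a nonabelian free group. The action of $F$ on $H_1(S)$ is abelian, and $\mathcal I_g/\mathcal K_g$ is abelian. So the second derived subgroup of $F$ lies in $\mathcal K_g$. Hence every domain other than a one-holed torus is big. Since $G$ is normal, $M$ permutes the tilings.

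Let $c$ be separating. Surround it by a four-holed sphere with nonseparating boundary curves. What remains on each side is an annulus or a chain of two-holed tori. This gives a tiling disjoint from $c$, with curves inside each side of genus at least two.

Let $c$ be a bounding pair. Extend it to $g-1$ curves cutting $S$ into a cycle of two-holed tori. Cut each of these into two pairs of pants, each containing one of its boundary curves. Join the pants in pairs across the original $g-1$ curves. This gives a tiling by four-holed spheres, disjoint from $c$, with curves inside both sides of $c$.

In either case, apply mapping classes supported on the sides of $c$. We obtain a finite set $\Theta$ of tilings, disjoint from $c$, whose curves fill each side other than a one-holed torus. Up to finite index, $G_\Theta$ is then supported on annuli about $c$ and on the possible one-holed torus. As it acts trivially on homology, $G_\Theta\approx\langle T_c\rangle$.

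Conversely, suppose $G_\Theta$ is virtually $\mathbb Z$, and take $1\ne x\in G_\Theta\cap M[3]$. If $x$ had an active component $Y$, then $G\cap M(Y)\le G_\Theta$ by (F7). So $Y$ would be a one-holed torus, which is impossible because $x$ acts trivially on homology.

Thus $x$ is a multitwist. Its support $R$ is disjoint from $\Theta$, so $G\cap\mathrm{Tw}(R)\le G_\Theta$. This intersection is generated by separating twists and bounding pair maps when $G=\mathcal I_g$ [Va], and by separating twists when $G=\mathcal K_g$ [BBM, Appendix]. So $G_\Theta$ contains $\langle T_c\rangle$ for some basic $c$. ∎

For the handlebody case we use three facts.

- If a nonzero power of $T_c$ lies in $\mathcal H_g$, then $c$ is a meridian [Mc].
- A one-holed torus bounded by a meridian contains exactly one nonperipheral meridian.
- Every curve in a four-holed sphere $Y$ bounded by meridians is a meridian, so $M(Y)\le\mathcal T_g$.

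**Lemma 6.3.** *Let $G=\mathcal H_g$ or $\mathcal T_g$.*

- (a) *Every meridian lies in a pants decomposition by meridians whose other curves are all nonseparating.*
- (b) *Up to commensurability, the distinguished subgroups that are virtually $\mathbb Z^{3g-3}$ are exactly the groups $\mathrm{Tw}(P)$, where $P$ is a pants decomposition by nonseparating meridians.*
- (c) *The finite intersections of these groups $\mathrm{Tw}(P)$ that have rank one are exactly the groups $\langle T_c\rangle$ with $c$ basic.*

*Proof.* (a) Choose a pants decomposition by meridians that contains the given curve and has as few separating curves as possible. Suppose it has a separating curve other than the given one. We may choose such a curve $c$ with a side containing no further separating curve of the decomposition.

Let $a_1,a_2$ be the other cuffs of the pair of pants adjacent to $c$ on that side. They are nonseparating, so they are connected within that side outside the pair of pants. In the four-holed sphere around $c$, replace $c$ by a curve separating $a_1$ from $a_2$. The new curve is a nonseparating meridian, contradicting minimality.

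(b) Let $P$ be as stated. Its dual graph is cubic and bridgeless, so every edge lies in a perfect matching (Schönberger's theorem; see [LP]). A perfect matching joins the pants into $g-1$ big four-holed spheres, and so gives a tiling contained in $P$.

Given an edge $uv$, there is an edge at $u$ not ending at $v$, because $g\ge3$. A matching through that edge gives a tiling containing the curve dual to $uv$. So $P$ is a union of tilings, and $\mathrm{Tw}(P)\approx G_P$ is distinguished.

Conversely, suppose $A=G_\Theta\cap M[3]$ is abelian of rank $3g-3$. Let $R$ be its reduction multicurve and $j$ the number of active components. Then
$$3g-3\le\operatorname{rank}(A\cap\mathrm{Tw}(R))+j\le|R|+j\le3g-3.$$
So $A$ contains a power of each twist about $R$, and $R$ consists of meridians. Moreover, every component other than a pair of pants is an active one-holed torus or four-holed sphere.

A one-holed torus cannot be active, since its meridian is preserved. An active four-holed sphere $Y$ is not cut by $\Theta$, so $M(Y)\le G_\Theta$, which is impossible. Thus $R$ is a pants decomposition, $G_\Theta\approx\mathrm{Tw}(R)$, and every tiling in $\Theta$ is contained in $R$.

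A pair of one-holed tori bounded by meridians is small. So all complementary components of these tilings have $\chi=-2$. Each side of a separating curve has odd Euler characteristic, so the tilings contain no separating curve. If $c\in R$ were separating, then $\Theta$ would not cut the four-holed sphere $Y$ around $c$. Again $M(Y)\le G_\Theta$, a contradiction.

(c) We have $\bigcap\mathrm{Tw}(P_i)=\mathrm{Tw}(\bigcap P_i)$, which gives one direction. For the other, given a basic $c$, take $P\ni c$ as in (a). Any other curve $b\in P$ can be replaced by $T_{b'}(b)$, where $b'$ crosses $b$ in the four-holed sphere around $b$. The new curve is again a nonseparating meridian. The resulting decompositions have only $c$ in common. ∎

By Lemmas 6.2 and 6.3, there is a permutation $\varphi$ of the basic vertices with
$$\Phi(\langle T_c\rangle)\approx\langle T_{\varphi(c)}\rangle.$$
Its inverse is induced by $\Psi$. We claim that for every basic $c$,
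$$\{\Phi(x)^{-1}\varphi(xc):x\in G\}\text{ is uniformly finite.}\tag{9}$$
Indeed, choose $\Theta$ with $\langle T_c\rangle\approx G_\Theta$. The cyclic group belonging to $\Phi(x)^{-1}\varphi(xc)$ is commensurable with the stabiliser of $\Phi(x)^{-1}\Phi_*(x\Theta)$. So (9) follows from Proposition 6.1(b).

In particular, $\Phi(G_c)$ tracks $\varphi(c)$. If $c'$ is a basic vertex disjoint from $c$, then $\langle T_{c'}\rangle\le G_c$. Hence a nonzero power of $T_{\varphi(c')}$ fixes $\varphi(c)$, and the two image vertices are disjoint. The same reasoning applies to $\Psi$. So $\varphi$ preserves disjointness in both directions, and
$$\Phi(G_A)\approx G_{\varphi(A)}\quad\text{for every finite set $A$ of basic vertices.}\tag{10}$$

### 6.3 Separating meridians

As in [HH], we recover a separating meridian by completing it with $3g-4$ nonseparating ones.

**Lemma 6.4.** *For $G=\mathcal H_g$ or $\mathcal T_g$, the map $\varphi$ extends to an automorphism of the disk complex.*

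*Proof.* Let $c$ be a separating meridian. If it has a side of genus one, let $m$ be the meridian inside that side. Otherwise, omit all references to $m$ below.

Call a finite set $A$ of nonseparating meridians disjoint from $c$ *admissible* if it contains a multicurve $Q$ with $3g-4$ components and fills each side of $c$ of genus at least two. Such sets exist: take $Q$ from Lemma 6.3(a), and for each $b\in Q\setminus\{m\}$ add a curve $T_{b'}(b)$ as in the proof of Lemma 6.3(c).

The only curves disjoint from all of $A$ are $c$ and $m$. So $G_A\approx\mathrm{Tw}(\{c,m\})$. By (10), $G_{\varphi(A)}$ is virtually abelian of the same rank.

The multicurve $\varphi(Q)$ consists of $3g-4$ nonseparating meridians. Its complement consists of pairs of pants and one four-holed sphere $Y$. Every curve disjoint from $\varphi(A)$ belongs to $\varphi(Q)$ or lies in $Y$, and is therefore a meridian. We make three observations about such curves.

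- The only nonseparating one is $\varphi(m)$, as we see by applying $\varphi^{-1}$.
- There is at most one separating one. Two would cross in $Y$, and their twists would generate a nonabelian free subgroup of $G_{\varphi(A)}$.
- There is at least one separating one. Otherwise, by (F7), the rank of $G_{\varphi(A)}$ would be too small.

Define $\varphi(c)$ to be this separating meridian. Unions of admissible sets are admissible, so the definition does not depend on $A$. Since $\varphi(xc)$ is the unique separating curve disjoint from $\varphi(xA)$, property (9) for the members of $A$ implies (9) for $c$.

Let $c'$ be any meridian disjoint from $c$. It is also disjoint from $m$, so $G_A$ virtually fixes $c'$. By (9) and (10), $G_{\varphi(A)}$ virtually fixes $\varphi(c')$. This group contains $T_{\varphi(c)}$, so $\varphi(c)$ and $\varphi(c')$ are disjoint.

The extension $\psi$ induced by $\Psi$ also preserves disjointness. Hence $\psi\varphi(c)$ is a separating curve disjoint from $A$, so it equals $c$. By symmetry, $\varphi$ and $\psi$ are inverse automorphisms. ∎

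### 6.4 Conclusion

We now use the following theorems, valid for $g\ge3$. In each complex, the simplices are the sets of pairwise disjoint vertices.

- **Korkmaz–Schleimer** [KS]. The natural map from $\mathcal H_g^\pm$ to the automorphism group of the complex of meridians is an isomorphism.
- **Kida** [Ki], extending [FI, BrM]. The natural maps from $M^\pm$ to the automorphism groups of the complex of separating curves, and of the complex of separating curves and bounding pairs, are isomorphisms.

*Proof of Theorem A.* By these theorems, $\varphi$ is induced by some $h\in\widehat G$. Choose finitely many basic vertices $c_1,\dots,c_l$ whose curves fill $S$. By (9), as $x$ ranges over $G$, the tuple
$$\big(\Phi(x)^{-1}hx\,c_j\big)_{j=1}^l$$
ranges over a uniformly finite set. The stabiliser of a filling tuple in $M^\pm$ is finite. So the set of elements $\Phi(x)^{-1}hx$ is uniformly finite, and $\Phi$ is at bounded distance from conjugation by $h$.

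Suppose $h'$ also works, and put $u=h^{-1}h'$. Then $u$ has finitely many $G$-conjugates, so it centralises a finite-index subgroup of $G$. It therefore commutes with a power of $T_c$ for every vertex $c$ of the relevant complex. Hence $u$ fixes every vertex, and $u=1$. ∎

*Proof of Corollary B.* Conjugation by an element of $\widehat G$ is an automorphism of $G$, hence a quasi-isometry. So Theorem A gives $\mathrm{QI}(G)\cong\widehat G$.

Let $q\colon\Gamma\to G$ be a quasi-isometry with quasi-inverse $\bar q$. The maps $\Phi_\gamma(x)=q(\gamma\bar q(x))$ have common control functions, and $\Phi_\gamma\Phi_\delta$ is at bounded distance from $\Phi_{\gamma\delta}$. Theorem A gives a homomorphism $\gamma\mapsto h_\gamma\in\widehat G$ for which all $\Phi_\gamma(1)^{-1}h_\gamma$ lie in one finite set.

The map $\gamma\mapsto\Phi_\gamma(1)$ is finite-to-one and coarsely onto $G$. So the homomorphism has finite kernel, and its image is at finite Hausdorff distance from $G$ in $M^\pm$. The image is therefore commensurable with $G$. ∎

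## References

- [AHHW] N. Andrew, S. Hensel, S. Hughes, R. Wade, *Problems on handlebody groups*, arXiv:2502.21177.
- [Be] J. Behrstock, *Asymptotic geometry of the mapping class group and Teichmüller space*, Geom. Topol. 10 (2006).
- [BKMM] J. Behrstock, B. Kleiner, Y. Minsky, L. Mosher, *Geometry and rigidity of mapping class groups*, Geom. Topol. 16 (2012).
- [BM1] J. Behrstock, Y. Minsky, *Dimension and rank for mapping class groups*, Ann. of Math. 167 (2008).
- [BM2] J. Behrstock, Y. Minsky, *Centroids and the rapid decay property in mapping class groups*, J. London Math. Soc. 84 (2011).
- [BBF] M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015).
- [BBM] M. Bestvina, K.-U. Bux, D. Margalit, *The dimension of the Torelli group*, J. Amer. Math. Soc. 23 (2010).
- [BLM] J. Birman, A. Lubotzky, J. McCarthy, *Abelian and solvable subgroups of the mapping class group*, Duke Math. J. 50 (1983).
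- [Bo] B. Bowditch, *Large-scale rank and rigidity of the Weil–Petersson metric*, Groups Geom. Dyn. 14 (2020).
- [BrM] T. Brendle, D. Margalit, *Commensurations of the Johnson kernel*, Geom. Topol. 8 (2004).
- [Br] J. Brock, *The Weil–Petersson metric and volumes of 3-dimensional hyperbolic convex cores*, J. Amer. Math. Soc. 16 (2003).
- [CK] I. Chifan, Y. Kida, *OE and W\* superrigidity results for actions by surface braid groups*, Proc. London Math. Soc. 111 (2015).
- [CEP] T. Church, M. Ershov, A. Putman, *On finite generation of the Johnson filtrations*, J. Eur. Math. Soc. 24 (2022).
- [EFW] A. Eskin, D. Fisher, K. Whyte, *Coarse differentiation of quasi-isometries I*, Ann. of Math. 176 (2012).
- [FI] B. Farb, N. Ivanov, *The Torelli geometry and its applications*, arXiv:math/0311123.
- [HP] M. Hagen, H. Petyt, *Projection complexes and quasimedian maps*, arXiv:2108.13232.
- [HS] M. Hagen, A. Sisto, *Coarse embeddings of products of trees as quasi-isometry invariants*, arXiv:2607.08356.
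- [Ha] U. Hamenstädt, *Geometry of the mapping class groups III: Quasi-isometric rigidity*, arXiv:math/0512429.
- [He] S. Hensel, *Rigidity and flexibility for handlebody groups*, Comment. Math. Helv. 93 (2018).
- [HH] S. Hensel, C. Horbez, *Measure equivalence rigidity of the handlebody groups*, arXiv:2111.10064.
- [HuS] D. Hume, A. Sisto, *Groups with no coarse embeddings into hyperbolic groups*, New York J. Math. 23 (2017).
- [Iv] N. Ivanov, *Subgroups of Teichmüller modular groups*, Amer. Math. Soc., 1992.
- [Jo] D. Johnson, *The structure of the Torelli group I*, Ann. of Math. 118 (1983).
- [Ki] Y. Kida, *Automorphisms of the Torelli complex and the complex of separating curves*, J. Math. Soc. Japan 63 (2011).
- [KS] M. Korkmaz, S. Schleimer, *Automorphisms of the disk complex*, arXiv:0910.2038.
- [LP] L. Lovász, M. Plummer, *Matching Theory*, North-Holland, 1986.
- [MM1] H. Masur, Y. Minsky, *Geometry of the complex of curves I*, Invent. Math. 138 (1999).
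- [MM2] H. Masur, Y. Minsky, *Geometry of the complex of curves II*, Geom. Funct. Anal. 10 (2000).
- [Mc] D. McCullough, *Homeomorphisms which are Dehn twists on the boundary*, Algebr. Geom. Topol. 6 (2006).
- [Su] S. Suzuki, *On homeomorphisms of a 3-dimensional handlebody*, Canad. J. Math. 29 (1977).
- [Va] W. Vautaw, *Abelian subgroups of the Torelli group*, Algebr. Geom. Topol. 2 (2002).
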